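# The sharp reduced Weyl law for pseudodifferential operators on rough domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $A$ be the Dirichlet realization, on a bounded open set $X\subset\mathbb R^n$, of a positive elliptic pseudodifferential operator of order $2m$ that commutes with a finite group of isometries. We prove that the remainder in Weyl's law for each isotypic component is at most $C\lambda^{n/2m}$ times the volume of the inner boundary layer of width $\lambda^{-1/2m}$. No regularity of $\partial X$ is assumed. Under the hypotheses of Ramacher's theorem, this replaces his remainder $O(\lambda^{(n-\varepsilon)/2m})$, $\varepsilon<1/2$, by the optimal $O(\lambda^{(n-1)/2m})$. For the Dirichlet Laplacian, it removes the logarithmic loss from the universal estimate of Netrusov and Safarov.

## 1. Introduction

### 1.1. Setting

Let $G\subset O(n)$ be a finite group and $Y\subset\mathbb R^n$ a compact $G$-invariant set. Let $A_0$ be a symmetric classical pseudodifferential operator on $\mathbb R^n$ of order $2m>0$. We assume that $A_0$ commutes with $G$ and that its principal symbol $a$ is positive on $Y\times(\mathbb R^n\setminus0)$.

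For a $G$-invariant open set $X\subset Y$, let $A$ be the Friedrichs extension in $L^2(X)$ of $u\mapsto (A_0u)|_X$, $u\in C_c^\infty(X)$. Its spectrum is discrete, by Gårding's inequality and Rellich's theorem. For an irreducible character $\chi$ of degree $d_\chi$, let $N_\chi(\lambda)$ be the number of eigenvalues $\le\lambda$ of $A$ in the $\chi$-isotypic component of $L^2(X)$, counted with multiplicity. Put

$$\gamma(X)=(2\pi)^{-n}\big|\{(x,\xi)\in X\times\mathbb R^n: a(x,\xi)<1\}\big|=\frac1{n(2\pi)^n}\int_X\int_{S^{n-1}}a^{-n/2m},$$

$$V_X(t)=\big|\{x\in X:\operatorname{dist}(x,\partial X)<t\}\big|.$$

### 1.2. Known results

Ramacher [R, Theorem 1] assumes that $(A_0u,u)\ge c\|u\|_{H^m}^2$ on $C_c^\infty(X)$ and that

$$\big|\{x\in\mathbb R^n:\operatorname{dist}(x,\partial X)<t\}\big|=O(t),\qquad t\to0. \tag{1}$$

He proves

$$N_\chi(\lambda)=\frac{d_\chi^2}{|G|}\gamma(X)\lambda^{n/2m}+O(\lambda^{(n-\varepsilon)/2m})\qquad\text{for every }\varepsilon<\tfrac12 .$$

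This extends a theorem of Levendorskii [Le] for trivial $G$. The sequel [CR] treats compact groups. I know of no better remainder in this generality.

More is known for special operators when $G$ is trivial.

* For the Dirichlet Laplacian, the remainder $O(\lambda^{(n-1)/2}\log\lambda)$ goes back to Courant [Co]; see Lapidus [La] for conditions such as (1). Netrusov and Safarov [NS, Theorem 1.8] bound the remainder, for every bounded domain and every $\lambda>0$, by
$$C_n\lambda^{(n-1)/2}\int_0^{\sqrt\lambda}V_X(1/t)\,dt. \tag{2}$$
This contains a logarithm even for smooth domains.
* For smooth boundaries, the sharp order is due to Seeley [Se] for the Laplacian and to Ivrii [Iv] for fractional Laplacians.
* Bronstein and Ivrii [BI] weakened the smoothness assumptions for differential operators. The introduction of [R] credits them with sharp estimates under (1), while [FL] describes their two-term result as requiring a $C^1$-Dini boundary. I rely on these two accounts, both of which concern differential operators only.
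* On Lipschitz domains, Frank and Larson [FL] prove two-term asymptotics for the Riesz means of the Laplacian of every positive order. Their theorem excludes the counting function itself.
* In the plane, Tang and Wang [TW] prove Pólya's one-sided inequality for simply connected domains. Baur [Ba] expresses the remainder for rectifiable Jordan domains as a sum of eigenphases.

### 1.3. New results

**Theorem 1.** *There are constants $C$ and $\lambda_0$, depending only on $A_0$, $Y$ and $G$, such that for every $G$-invariant open set $X\subset Y$, every $\chi$ and every $\lambda\ge\lambda_0$,*

$$\Big|N_\chi(\lambda)-\frac{d_\chi^2}{|G|}\gamma(X)\lambda^{n/2m}\Big|\le C\lambda^{n/2m}\,V_X(\lambda^{-1/2m}). \tag{3}$$

**Corollary 2.** *Under the hypotheses of [R, Theorem 1],*

$$N_\chi(\lambda)=\frac{d_\chi^2}{|G|}\gamma(X)\lambda^{n/2m}+O(\lambda^{(n-1)/2m}).$$

*If (1) is replaced by $V_X(t)=O(t^\vartheta)$ with $0<\vartheta\le1$, the remainder is $O(\lambda^{(n-\vartheta)/2m})$.*

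**Corollary 3.** *For $A_0=(-\Delta)^m$ with any real $m>0$, the bound (3) holds for all bounded $G$-invariant open sets and all $\lambda>0$, with $C=C(n,m,G)$. In particular, the counting function $N$ of the Dirichlet Laplacian on any bounded open set satisfies*

$$\Big|N(\lambda)-\frac{|B_1|\,|X|}{(2\pi)^n}\lambda^{n/2}\Big|\le C_n\lambda^{n/2}V_X(\lambda^{-1/2})\qquad(\lambda>0), \tag{4}$$

*where $B_1$ is the unit ball.*

Since $V_X$ is nondecreasing, (4) implies (2), apart from the value of the constant. It gains a factor $\log\lambda$ whenever $V_X(t)\asymp t$, for example on every Lipschitz domain.

**Optimality.** Let $A_0=-\Delta$, $n\ge2$, and let $X$ be Lipschitz. By [FL, Theorem 1.1],

$$\int_0^\lambda\big(N(\mu)-\gamma(X)\mu^{n/2}\big)\,d\mu\sim-c_n\mathcal H^{n-1}(\partial X)\lambda^{(n+1)/2},\qquad c_n>0.$$

We have $N=\sum_\chi N_\chi$ and $\sum_\chi d_\chi^2=|G|$. Hence, for every $G$ and every such $X$, there is a character $\chi$ for which the $O$ in Corollary 2 cannot be replaced by $o$.

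### 1.4. Method

We reduce the problem to counting the negative eigenvalues of a semiclassical operator with real symbol $p$, truncated to a set. This count is the phase of a determinant, and the phase remains defined when $p$ is replaced by $p-iv$ with $v\ge0$.

Suppose that the absorption $v$ leaves undamped only waves that advance in one coordinate direction. Then a complex deformation computes the phase with an error of boundary size (Section 4). A matrix identity expresses the phase for $p$ as an alternating sum of such phases (Section 5). We never have to describe how waves reflect at the boundary.

Several ingredients are classical. Phases of determinants come from Krein's theory of the spectral shift, and the calculus of truncated operators follows Widom's approach to Szegő theorems. The deformation is a truncated Combes–Thomas conjugation, as in the multiple commutator method of Jensen, Mourre and Perry [JMP]. The alternating sum is modelled on the McKean–Singer cancellation.

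## 2. Truncated operators

Write $\langle x\rangle=(1+|x|^2)^{1/2}$, and let $\|\cdot\|_1$, $\|\cdot\|_2$ be the trace and Hilbert–Schmidt norms.

Fix $R>0$. Let $\mathcal S$ be the algebra of smooth functions $b(x,\xi)$ on $\mathbb R^{2n}$ that equal a constant $b_\infty$ for $|\xi|\ge R$ and have finite norms $|b|_l=\max_{|\alpha|\le l}\sup|\partial^\alpha b|$ for all $l$. Let $\mathcal S_0$ be the Fréchet space of smooth $\sigma$ such that $\langle\xi\rangle^N\partial^\alpha\sigma$ is bounded for all $N,\alpha$.

Fix $c_0>0$. A real symbol $p\in\mathcal S$ is *admissible* if

$$p_\infty>0\qquad\text{and}\qquad |p|+|\nabla_\xi p|\ge c_0\ \text{ everywhere}.$$

**Convention.** In Sections 2–6, $Z$ is a bounded measurable set and $0<h\le h_0\le1$. Symbols may depend on $h$ and on other parameters. Unless their norms are displayed, they stay in bounded subsets of $\mathcal S$ or $\mathcal S_0$. Constants and $h_0$ may depend on $n,R,c_0,G$ and these bounded subsets, but never on $h$ or $Z$.

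Let $\operatorname{Op}(b)=b^w(x,hD)$ be the semiclassical Weyl quantization. We use the following standard facts [Z, Chapter 4].

* $\operatorname{Op}(b)$ is uniformly bounded, $\operatorname{Op}(b)^*=\operatorname{Op}(\bar b)$, and $[\operatorname{Op}(b),x_j]=-ih\operatorname{Op}(\partial_{\xi_j}b)$.
* For $b,b'\in\mathcal S$, we have $\operatorname{Op}(b)\operatorname{Op}(b')=\operatorname{Op}(bb')+h\operatorname{Op}(\sigma)$. Each $\mathcal S_0$-seminorm of $\sigma$ is at most $C|b|_l|b'|_l$ for some $l$.
* If $b\ge c>0$, then $\operatorname{Op}(b)\ge c/2$ for small $h$ (Gårding's inequality).
* For $\sigma\in\mathcal S_0$, the kernel $k_\sigma$ of $\operatorname{Op}(\sigma)$ satisfies
$$|(h\partial_{x,y})^\alpha k_\sigma(x,y)|\le C_{\alpha,N}\,h^{-n}\langle(x-y)/h\rangle^{-N}. \tag{5}$$

We regard $L^2(Z)$ as a subspace of $L^2(\mathbb R^n)$ and put

$$T(b)=1_Z\operatorname{Op}(b)1_Z\ \text{ on }L^2(Z),\qquad I(f)=(2\pi h)^{-n}\int_Z\int_{\mathbb R^n}f\,d\xi\,dx.$$

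### 2.1. A boundary weight

Define

$$\kappa_h(x)=h^{-n}\langle x/h\rangle^{-n-2},\qquad w=h+\kappa_h*1_{Z^c},\qquad r=h^{-n}\int_Zw.$$

The corresponding properties of $\kappa_h$ give

$$h\le w\le C,\qquad |(h\partial)^\alpha w|\le C_\alpha w,\qquad w(x)\le C\langle(x-y)/h\rangle^{n+2}w(y). \tag{6}$$

Let $\omega_Z(t)=\sup_{|y|\le t}|Z\setminus(Z+y)|$. The function $y\mapsto|Z\setminus(Z+y)|$ is subadditive, so

$$\omega_Z(lt)\le l\,\omega_Z(t)\qquad(l=1,2,\dots). \tag{7}$$

Since $\int_Z\kappa_h*1_{Z^c}=\int\kappa_h(y)\,|Z\setminus(Z+y)|\,dy$, it follows that

$$r\le Ch^{-n}\big(\omega_Z(h)+h|Z|\big). \tag{8}$$

Next put

$$\Lambda=(1-h^2\Delta)^n,\qquad K=\Lambda^{-1}w^{1/2}:L^2(Z)\to L^2(\mathbb R^n),\qquad W=K^*K.$$

The operator $K$ is injective, $\|K\|\le C$, and $\|K\|_2^2=C_nr$.

The core of the paper is the following Szegő-type theorem. Here $n_-$ denotes the number of negative eigenvalues.

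**Theorem 4.** *Let $p$ be admissible. Uniformly for $t$ in a bounded real interval,*

$$n_-\big(T(p)+tW\big)=I(1_{\{p<0\}})+O(r).$$

### 2.2. Negligible operators

For a bounded operator $E$ on $L^2(Z)$, let $\|E\|_W\in[0,\infty]$ be the least constant such that

$$|(Eu,v)|\le\|E\|_W\|Ku\|\|Kv\|\qquad\text{for all }u,v.$$

If it is finite, then $E=K^*JK$ with $\|J\|=\|E\|_W$. Consequently

$$\|E\|\le C\|E\|_W,\qquad\|E\|_1\le Cr\|E\|_W. \tag{9}$$

Put $\delta_jE=h^{-1}[E,x_j]$. This is a derivation, and $\delta_jT(b)=T(-i\partial_{\xi_j}b)$. We call $E$ *negligible* if $\|\delta_j^lE\|_W\le C_l$ for all $j$ and all $l\ge0$, uniformly in $h$ and $Z$.

**Lemma 5.** *There is an integer $\ell=\ell(n)$ such that the following hold for $b,b'\in\mathcal S$ and $\sigma\in\mathcal S_0$.*

*(a) $\|ET(b)\|_W+\|T(b)E\|_W\le C|b|_\ell\|E\|_W$.*

*(b) $\|T(b)T(b')-T(bb')\|_W\le C|b|_\ell|b'|_\ell$.*

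*(c) $T(\sigma)$ is trace class, and $\operatorname{tr}T(\sigma)=I(\sigma)$.*

*(d) The operators $W$, $hT(\sigma)$ and $T(b)T(b')-T(bb')$ are negligible. If $E$ is negligible, so are $ET(b)$ and $T(b)E$.*

*Proof.* For $u\in L^2(Z)$ we have $u=w^{-1/2}\Lambda Ku$. Integrating by parts and using (5) and (6), we get

$$|(h\partial)^\alpha\operatorname{Op}(\sigma)u(x)|\le C_{\alpha,N}\int h^{-n}\langle(x-y)/h\rangle^{-N}w(y)^{-1/2}|Ku(y)|\,dy. \tag{10}$$

Schur's test and (6) then give

$$\|w^{1/2}\operatorname{Op}(\sigma)u\|\le C\|Ku\|,\qquad h\|\Lambda w^{-1/2}\operatorname{Op}(\sigma)u\|\le C\|Ku\|. \tag{11}$$

By (10) and Cauchy–Schwarz,

$$|\operatorname{Op}(\sigma)u(x)|^2\le C\int\kappa_h(x-y)w(y)^{-1}|Ku(y)|^2\,dy.$$

Integrating over $x\in Z^c$ and using $\kappa_h*1_{Z^c}\le w$ gives

$$\|1_{Z^c}\operatorname{Op}(\sigma)u\|\le C\|Ku\|. \tag{12}$$

The constants in (11) and (12) are controlled by a fixed finite set of seminorms of $\sigma$, depending only on $n$.

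The first bound in (11), with $\sigma=b-b_\infty$, gives $\|KT(b)u\|\le C|b|_\ell\|Ku\|$. Applied to $b$ and $\bar b$, this proves (a).

Since $(T(\sigma)u,v)=(\Lambda w^{-1/2}\operatorname{Op}(\sigma)u,Kv)$, the second bound in (11) gives $\|hT(\sigma)\|_W\le C$. With $\sigma$ from the composition formula,

$$T(b)T(b')-T(bb')=hT(\sigma)-1_Z\operatorname{Op}(b-b_\infty)1_{Z^c}\operatorname{Op}(b'-b'_\infty)1_Z.$$

Together with (12), this proves (b).

For (c), write $T(\sigma)=(1_Z\Lambda^{-1})(\Lambda\operatorname{Op}(\sigma)1_Z)$. Both factors are Hilbert–Schmidt, and the trace of their product is $\int_Zk_\sigma(x,x)\,dx=I(\sigma)$.

For (d), put $\phi(\xi)=\langle\xi\rangle^{-4n}$. Then

$$\delta_j^lW=1_Zw^{1/2}\big((-i\partial_j)^l\phi\big)(hD)\,w^{1/2}1_Z,\qquad|\partial_j^l\phi|\le C_l\phi.$$

So $W$ is negligible. The other assertions follow from the bounds above and Leibniz's rule. ∎

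**Lemma 6.** *Let $0<\varepsilon\le1$, and let $\beta,\sigma$ lie in a bounded subset of $\mathcal S$, with $\sigma_\infty=0$ and $|\beta|\ge c\varepsilon$. Let $\|E\|_W,\|E'\|_W\le C$. Suppose that $Q=T(\beta)+E$ is invertible, with $\|Q^{-1}\|\le C/\varepsilon$. Then*

$$\big|\operatorname{tr}\big(Q^{-1}(T(\sigma)+E')\big)-I(\sigma/\beta)\big|\le C'\varepsilon^{-\ell-2}r.$$

*Proof.* We have $|\sigma/\beta|_\ell\le C\varepsilon^{-\ell-1}$. By Lemma 5(a),(b),

$$T(\sigma)+E'=Q\,T(\sigma/\beta)+E'',\qquad\|E''\|_W\le C\varepsilon^{-\ell-1}.$$

Multiply by $Q^{-1}$, take traces, and use Lemma 5(c) and (9). ∎

## 3. The phase of a dissipative operator

Let $\log$ be the branch on $\mathbb C\setminus i[0,\infty)$ with $\arg=\operatorname{Im}\log\in(-3\pi/2,\pi/2)$. Thus $\arg$ equals $0$ on the positive axis and $-\pi$ on the negative axis.

Let $B,B'$ be bounded operators whose spectra avoid $i[0,\infty)$, with $B-B'$ trace class. By the holomorphic functional calculus and the resolvent identity, $\log B-\log B'$ is trace class. Define

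$$\Phi(B,B')=\operatorname{Im}\operatorname{tr}(\log B-\log B').$$

This is additive under direct sums, and $\Phi(B,B'')=\Phi(B,B')+\Phi(B',B'')$. If $B_s$ is a path of such operators and $B_s-B'$ is $C^1$ in trace norm, differentiating the Cauchy integral gives

$$\frac d{ds}\Phi(B_s,B')=\operatorname{Im}\operatorname{tr}(B_s^{-1}\dot B_s). \tag{13}$$

If $B$ is self-adjoint and invertible, and $B-c$ is trace class for some $c>0$, then

$$\Phi(B,c)=-\pi\,n_-(B). \tag{14}$$

We call $B$ *dissipative* if $\operatorname{Im}B=(B-B^*)/2i\le0$. The spectrum of an invertible dissipative operator avoids $i[0,\infty)$.

In the next lemma, operators act on $L^2(Z)\otimes\mathbb C^k$, and $K,W$ act componentwise.

**Lemma 7.** *Let $B$ be invertible and dissipative.*

*(a) If $M$ is invertible and $M-1$ is trace class, then $\Phi(M^*BM,B)=0$.*

*(b) Suppose that $\operatorname{Im}B\le-W$, that $\|E\|_W<\infty$, and that $B+E$ is invertible and dissipative. Then, with an absolute constant $C$,*

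$$|\Phi(B+E,B)|\le|\operatorname{tr}(B^{-1}E)|+C\|E\|_W^2\,|\operatorname{tr}(B^{-1}W)|.$$

*Proof.* (a) The operator $1+\zeta(M-1)$ is invertible for $\zeta$ outside a closed discrete subset of $\mathbb C$. Choose a smooth path $\zeta(s)$ from $0$ to $1$ that avoids this set, and put $M_s=1+\zeta(s)(M-1)$. Each $B_s=M_s^*BM_s$ is invertible and dissipative. By cyclicity of the trace,

$$\operatorname{tr}(B_s^{-1}\dot B_s)=2\operatorname{Re}\operatorname{tr}(M_s^{-1}\dot M_s).$$

This is real, so (13) proves (a).

(b) For $0\le s<1$ we have $\operatorname{Im}(B+sE)\le-(1-s)W$, so $B+sE$ is injective. As a compact perturbation of $B$, it is therefore invertible. It is also invertible for $s=1$, by assumption.

Let $\mu_j$ be the nonzero eigenvalues of $B^{-1}E$, with algebraic multiplicity. By the previous paragraph, none lies in $(-\infty,-1]$. By (13) and Lidskii's theorem, which says that the trace is the sum of the eigenvalues [Si, Chapter 3],

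$$\Phi(B+E,B)=\operatorname{Im}\int_0^1\sum_j\frac{\mu_j}{1+s\mu_j}\,ds=\sum_j\operatorname{Arg}(1+\mu_j),$$

where $\operatorname{Arg}$ is the principal argument. We have $|\operatorname{Arg}(1+\mu)-\operatorname{Im}\mu|\le C|\mu|^2$. This follows from Taylor's formula if $|\mu|\le\frac12$, and from $|\operatorname{Arg}|\le\pi$ otherwise. Hence

$$|\Phi(B+E,B)|\le|\operatorname{tr}(B^{-1}E)|+C\sum_j|\mu_j|^2.$$

Write $E=K^*JK$ and $H=KB^{-1}K^*$. The $\mu_j$ are also the nonzero eigenvalues of $HJ$. Weyl's inequality [Si, Chapter 1] gives

$$\sum_j|\mu_j|^2\le\|HJ\|_2^2\le\|E\|_W^2\|H\|_2^2.$$

Finally,

$$\operatorname{Im}B^{-1}=(B^{-1})^*(-\operatorname{Im}B)B^{-1}\ge(B^{-1})^*WB^{-1},$$

so $\operatorname{Im}H\ge H^*H$. Therefore $\|H\|_2^2\le\operatorname{Im}\operatorname{tr}H=\operatorname{Im}\operatorname{tr}(B^{-1}W)$. ∎

## 4. Symbols with absorption

Fix an admissible $p$. Let $f_1,\dots,f_{2n+2}$ be the functions

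$$\pm p,\quad\pm\partial_{\xi_1}p,\quad\dots,\quad\pm\partial_{\xi_n}p.$$

There is $c_1>0$ such that $\max_jf_j\ge3c_1$ everywhere. Choose $\alpha\in C^\infty(\mathbb R;[0,1])$ equal to $1$ on $(-\infty,c_1]$ and to $0$ on $[2c_1,\infty)$. For $S\subset\{1,\dots,2n+2\}$, put

$$v_j=\alpha(f_j)^2,\qquad v_S=\sum_{j\in S}v_j,\qquad b_S=p-iv_S.$$

These symbols lie in $\mathcal S$. Since $T(\alpha(f_j))^2\ge0$, Lemma 5(b) gives a constant $C_1$ with $T(v_S)\ge-C_1W$ for all $S$. Set

$$\tau=2C_1+2,\qquad B_S=T(b_S)-i\tau W\qquad(S\ne\emptyset).$$

Then $\operatorname{Im}B_S\le-W$, so $B_S$ is injective. It differs from the nonzero scalar $b_{S,\infty}$ by a trace class operator, and is therefore invertible.

**Proposition 8.** *If $S\neq\emptyset$, then*

$$\Phi(B_S,b_{S,\infty})=I(\arg b_S-\arg b_{S,\infty})+O(r), \tag{15}$$

*and, for every negligible $E$,*

$$\operatorname{tr}(B_S^{-1}E)=O(r). \tag{16}$$

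The integrand in (15) is defined almost everywhere, because $\{p=0\}$ is a null set.

*Proof.* Fix $j\in S$, write $f=f_j$, and drop the subscript $S$. The function $f$ is bounded, and $v\ge1$ wherever $f\le c_1$. Hence there is a constant $C_2$ such that

$$f+C_2v\ge c_1\quad\text{everywhere}. \tag{17}$$

*Step 1: the deformation.* We define a derivation $\mathcal D$ and a scalar $z_\varepsilon$ as follows.

* If $f=\pm\partial_{\xi_k}p$, let $\mathcal D=\pm\delta_k$ on operators, $\mathcal D=\mp i\partial_{\xi_k}$ on symbols, and $z_\varepsilon=1$.
* If $f=\pm p$, let $\mathcal D=0$ and $z_\varepsilon=1\mp i\varepsilon$.

In both cases $\mathcal DT(b)=T(\mathcal Db)$. Put $L=\ell+2$. For an operator or a symbol $Q$, let

$$Q_\varepsilon=\sum_{l=0}^L\frac{\varepsilon^l}{l!}\mathcal D^lQ,\qquad\text{so that}\qquad\frac{d}{d\varepsilon}Q_\varepsilon=\mathcal DQ_\varepsilon-\frac{\varepsilon^L}{L!}\mathcal D^{L+1}Q. \tag{18}$$

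Then $B_\varepsilon=T(b_\varepsilon)-i\tau W_\varepsilon$ and $(b_\varepsilon)_\infty=b_\infty$.

*Step 2: invertibility.* In both cases,

$$-\operatorname{Im}(z_\varepsilon b_\varepsilon)=v+\varepsilon f+O(\varepsilon^2)=(1-C_2\varepsilon)v+\varepsilon\big(f+C_2v+O(\varepsilon)\big),$$

where the error terms are measured in $\mathcal S$. Since $W$ is negligible, we also have $\|z_\varepsilon W_\varepsilon-W\|_W\le C\varepsilon$.

Choose a constant $\varepsilon_0\in(0,1]$ so small that, for $\varepsilon\le\varepsilon_0$, we have $C_2\varepsilon\le1$ and $\operatorname{Re}(z_\varepsilon W_\varepsilon)\ge W/2$, and the last bracket above is at least $c_1/2$. This is possible by (17). Gårding's inequality gives

$$-\operatorname{Im}(z_\varepsilon B_\varepsilon)\ge-C_1W+\tfrac14c_1\varepsilon+\tfrac12\tau W.$$

Thus, with $c=c_1/4$,

$$\operatorname{Im}(z_\varepsilon B_\varepsilon)\le-c\varepsilon,\qquad\operatorname{Im}(z_\varepsilon b_\varepsilon)\le-c\varepsilon\qquad(0<\varepsilon\le\varepsilon_0). \tag{19}$$

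Since $\operatorname{Re}z_\varepsilon=1$, the spectrum of $B_\varepsilon$ and the range of $b_\varepsilon$ avoid $i[0,\infty)$. Moreover $\|B_\varepsilon^{-1}\|\le C/\varepsilon$ and $|b_\varepsilon|\ge\varepsilon/C$.

*Step 3: proof of (15).* Put

$$F(\varepsilon)=\Phi(B_\varepsilon,b_\infty)-I(\arg b_\varepsilon-\arg b_\infty).$$

We claim that

$$\operatorname{tr}(B_\varepsilon^{-1}\mathcal DB_\varepsilon)=0,\qquad I(\mathcal Db_\varepsilon/b_\varepsilon)=0.$$

Only the case $\mathcal D\ne0$ needs proof. The first expression is $\pm h^{-1}\operatorname{tr}(B_\varepsilon^{-1}[B_\varepsilon-b_\infty,x_k])$. It vanishes by cyclicity, because $B_\varepsilon-b_\infty$ is trace class and commutes with $B_\varepsilon^{-1}$, and $x_k$ is bounded on $Z$. The second is the integral of a $\xi_k$-derivative of $\log b_\varepsilon-\log b_\infty$, which is smooth and compactly supported in $\xi$. This proves the claim.

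By (13) and (18), we now have

$$F'(\varepsilon)=-\frac{\varepsilon^L}{L!}\operatorname{Im}\Big(\operatorname{tr}(B_\varepsilon^{-1}\mathcal D^{L+1}B)-I\big(\mathcal D^{L+1}b/b_\varepsilon\big)\Big).$$

Lemma 6 gives $|F'(\varepsilon)|\le C\varepsilon^{L-\ell-2}r=Cr$.

To estimate $F(\varepsilon_0)$, use the paths $(1-s)b_\infty+sB_{\varepsilon_0}$ and $(1-s)b_\infty+sb_{\varepsilon_0}$, $0\le s\le1$. Since $b_\infty$ is a value of $b_{\varepsilon_0}$, both paths satisfy (19) with $\varepsilon=\varepsilon_0$. Apply (13) and Lemma 6 along them, with $\sigma=b_{\varepsilon_0}-b_\infty$ and $E'=-i\tau W_{\varepsilon_0}$. This gives $|F(\varepsilon_0)|\le Cr$.

Hence $|F(\varepsilon)|\le Cr$ on $(0,\varepsilon_0]$. Now let $\varepsilon\to0$ with $h$ and $Z$ fixed. Then $B_\varepsilon-B\to0$ in trace norm, and the spectrum of $B$ avoids the cut. So $\Phi(B_\varepsilon,b_\infty)\to\Phi(B,b_\infty)$. The integral converges by bounded convergence. This proves (15).

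*Step 4: proof of (16).* By (18) and Leibniz's rule,

$$\frac d{d\varepsilon}\big(B_\varepsilon^{-1}E_\varepsilon\big)=\mathcal D\big(B_\varepsilon^{-1}E_\varepsilon\big)+\frac{\varepsilon^L}{L!}\Big(B_\varepsilon^{-1}(\mathcal D^{L+1}B)B_\varepsilon^{-1}E_\varepsilon-B_\varepsilon^{-1}\mathcal D^{L+1}E\Big).$$

The first term on the right has trace zero. By (9), we have $\|\mathcal D^{L+1}B\|\le C$ and $\|E_\varepsilon\|_1+\|\mathcal D^{L+1}E\|_1\le Cr$. Thus the derivative of $\operatorname{tr}(B_\varepsilon^{-1}E_\varepsilon)$ is $O(\varepsilon^{L-2}r)=O(r)$. Its value at $\varepsilon_0$ is $O(r)$. Integrating down to $\varepsilon=0$ proves (16). ∎

## 5. Proof of Theorem 4

The operator $T(p)+tW$ is a compact perturbation of $p_\infty$. For $t=-i$ it is injective, hence invertible. By the analytic Fredholm theorem, it is invertible for all $t$ outside a discrete set. Since $n_-(T(p)+tW)$ is monotone in real $t$, we may assume that

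$$B_\emptyset:=T(p)+tW$$

is invertible. Note that $b_\emptyset=p$.

*Step 1: an identity between symbols.* Choose $\rho\in C^\infty(\mathbb R;[0,1])$ equal to $0$ on $(-\infty,2c_1]$ and to $1$ on $[3c_1,\infty)$. Put

$$q_j=\rho(f_j)\Big(\sum_k\rho(f_k)^2\Big)^{-1/2}\in\mathcal S.$$

Then

$$\sum_jq_j^2=1,\qquad q_jv_j=0. \tag{20}$$

Consider the exterior algebra of $\mathbb C^{2n+2}$ with its orthonormal basis $(e_S)$. Let $\Gamma_j$ be the sum of exterior multiplication by $e_j$ and its adjoint. These matrices are self-adjoint, anticommute pairwise, and satisfy

$$\Gamma_j^2=1,\qquad\Gamma_je_S=\pm e_{S\triangle\{j\}}.$$

By (20), $\sum_jq_j\Gamma_j$ is unitary at every point. It exchanges the even and odd parts of the exterior algebra. It commutes with $\operatorname{diag}(b_S)$, because

$$q_j\,(b_S-b_{S\triangle\{j\}})=\pm iq_jv_j=0.$$

Let $U$ be its restriction to the odd part. Let $\mathbf b_{\rm ev}$ and $\mathbf b_{\rm odd}$ be the two blocks of $\operatorname{diag}(b_S)$. Then

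$$U^*\mathbf b_{\rm ev}U=\mathbf b_{\rm odd}. \tag{21}$$

In particular, the two blocks have the same eigenvalues, so

$$\sum_S(-1)^{|S|}\arg b_S=0\qquad\text{wherever }p\ne0. \tag{22}$$

From now on we identify the even and odd parts by the constant unitary $U_\infty$. Then $U_\infty=1$, and $\mathbf b_{\rm ev}$ and $\mathbf b_{\rm odd}$ have the same value at infinity.

*Step 2: the corresponding operators.* Put

$$B_{\rm ev}=\bigoplus_{|S|\text{ even}}B_S,\qquad B_{\rm odd}=\bigoplus_{|S|\text{ odd}}B_S.$$

Both are invertible and dissipative, and their difference is trace class. The empty set is even. Hence $\operatorname{Im}B_{\rm odd}\le-W$, and Proposition 8 applies to every block of $B_{\rm odd}$.

The operator $T(U-1)$ is trace class. We can therefore choose $\zeta$ with $|\zeta-1|\le h$ such that

$$M=T(\widetilde U),\qquad\widetilde U=1+\zeta(U-1),$$

is invertible. By (21), $\widetilde U^*\mathbf b_{\rm ev}\widetilde U=\mathbf b_{\rm odd}+h\sigma$, where the entries of $\sigma$ are bounded in $\mathcal S_0$. Lemma 5(d) now shows that all entries of

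$$E=M^*B_{\rm ev}M-B_{\rm odd}$$

are negligible.

The operator $B_{\rm odd}+E=M^*B_{\rm ev}M$ is invertible and dissipative. By the two parts of Lemma 7,

$$|\Phi(B_{\rm ev},B_{\rm odd})|=|\Phi(B_{\rm odd}+E,B_{\rm odd})|\le|\operatorname{tr}(B_{\rm odd}^{-1}E)|+C|\operatorname{tr}(B_{\rm odd}^{-1}W)|.$$

Since $B_{\rm odd}$ is block diagonal, these traces involve only the diagonal entries of $E$ and $W$. By (16), both are $O(r)$. We have shown that

$$\sum_S(-1)^{|S|}\Phi(B_S,b_{S,\infty})=O(r).$$

*Step 3: conclusion.* Insert (14) for $S=\emptyset$ and (15) for $S\ne\emptyset$, and then use (22):

$$-\pi n_-(B_\emptyset)=-\sum_{S\ne\emptyset}(-1)^{|S|}I(\arg b_S-\arg b_{S,\infty})+O(r)=I(\arg p)+O(r).$$

Since $\arg p=-\pi1_{\{p<0\}}$ almost everywhere, Theorem 4 follows. ∎

## 6. Isotypic components

We now indicate the underlying set by a subscript.

**Proposition 9.** *Let $X$ be bounded, measurable and $G$-invariant. Let $p$ be admissible, with $p(gx,g\xi)=p(x,\xi)$ for all $g\in G$. Then the number of negative eigenvalues of $T_X(p)$ in the $\chi$-isotypic component is*

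$$\frac{d_\chi^2}{|G|}I_X(1_{\{p<0\}})+O\big(h^{-n}(\omega_X(h)+h|X|)\big).$$

*Proof.* Choose $x_0$ with trivial stabilizer, and put

$$\mathcal F=\{x:x\cdot x_0>x\cdot gx_0\ \text{ for all }g\ne e\},\qquad Z=X\cap\mathcal F.$$

The cones $g\mathcal F$ partition $\mathbb R^n$ up to a null set. Any two of them are separated by a hyperplane through the origin.

*The size of the new boundary.* For a unit vector $\nu$, let $H=\{x:x\cdot\nu\le h\}$. Then

$$|X\cap\{0<x\cdot\nu\le h\}|=|X\cap H|-|(X+h\nu)\cap H|\le\omega_X(h).$$

For $|y|\le h$, the set $Z\setminus(Z+y)$ is covered by $X\setminus(X+y)$ and $|G|-1$ such slabs. Therefore

$$\omega_Z(h)\le|G|\,\omega_X(h). \tag{23}$$

*The interaction between two cones.* Let $Z_1=g_1Z$ and $Z_2=g_2Z$ with $g_1\neq g_2$, and let $w_i,K_i$ be the associated weights and operators. Choose a unit vector $\nu$ with $Z_1\subset\{x\cdot\nu<0\}$ and $Z_2\subset\{x\cdot\nu>0\}$. We claim that

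$$|(\operatorname{Op}(p)u_1,u_2)|\le C\|K_1u_1\|\|K_2u_2\|\qquad(u_i\in L^2(Z_i)). \tag{24}$$

Let $\theta\in C^\infty(\mathbb R)$ equal $1$ on $(-\infty,0]$ and $0$ on $[1,\infty)$. Using $u_i=w_i^{-1/2}\Lambda K_iu_i$, we get $(\operatorname{Op}(p)u_1,u_2)=(JK_1u_1,K_2u_2)$, where $J$ has the kernel

$$\Lambda_x\Lambda_y\Big(w_2(x)^{-1/2}\,\theta(-x\cdot\nu/h)\,k_{p-p_\infty}(x,y)\,\theta(y\cdot\nu/h)\,w_1(y)^{-1/2}\Big).$$

On its support we have $x\cdot\nu\ge-h$ and $y\cdot\nu\le h$. Hence $w_1(x)\ge c$ and $w_2(y)\ge c$ there, and (6) gives

$$w_2(x)^{-1/2}w_1(y)^{-1/2}\le C\langle(x-y)/h\rangle^{n+2}.$$

By (5) and (6), the kernel is $O(\kappa_h(x-y))$. Schur's test proves (24).

*Bracketing.* Summing (24) over pairs of cones gives

$$\bigoplus_{g\in G}\big(T_{gZ}(p)-CW_{gZ}\big)\le T_X(p)\le\bigoplus_{g\in G}\big(T_{gZ}(p)+CW_{gZ}\big).$$

Use the group action to identify $L^2(X)$ with $\mathbb C[G]\otimes L^2(Z)$. Then $G$ acts by the regular representation on the first factor. Since $p$, $\kappa_h$ and $\Lambda$ are invariant, the outer operators become $1\otimes(T_Z(p)\mp CW_Z)$.

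The $\chi$-isotypic part of $\mathbb C[G]$ has dimension $d_\chi^2$. By the min-max principle, the required number lies between the two numbers $d_\chi^2\,n_-(T_Z(p)\pm CW_Z)$. Now apply Theorem 4, (8), (23), and the identity $I_X(1_{\{p<0\}})=|G|\,I_Z(1_{\{p<0\}})$. ∎

## 7. Proof of the main results

*Proof of Theorem 1.* We use the standard calculus of the classes $S^\mu=S^\mu_{1,0}$ [H, Section 18.1].

*Step 1: a globally elliptic operator.* Choose a real $G$-invariant $\psi\in C_c^\infty(\mathbb R^n)$ that equals $1$ near $Y$ and is supported where $a$ is positive. Replace $A_0$ by

$$\psi A_0\psi+(1-\psi)\langle D\rangle^{2m}(1-\psi).$$

This changes neither $A$ nor $\gamma(X)$ for any $X\subset Y$.

The new operator has a symbol in $S^{2m}$, with estimates uniform in $x$. For $|\xi|\ge1$, this symbol agrees modulo $S^{2m-1}$ with a $G$-invariant homogeneous function, still called $a$, such that $a\asymp|\xi|^{2m}$. Gårding's inequality gives

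$$c\langle D\rangle^{2m}-C\le A_0\le C\langle D\rangle^{2m}. \tag{25}$$

Here and below, operator inequalities refer to quadratic forms on Schwartz functions.

*Step 2: localization in frequency.* Put $h=\lambda^{-1/2m}$ and $P=h^{2m}A_0-1$. Choose smooth radial functions $\theta_0,\theta_1,\theta_2\ge0$ with

$$\sum_j\theta_j^2=1,\quad\operatorname{supp}\theta_0\subset\{|\xi|\le\eta\},\quad\theta_1\in C_c^\infty(\mathbb R^n\setminus0),\quad\operatorname{supp}\theta_2\subset\{|\xi|\ge1/\eta\}.$$

Write $\Theta_j=\theta_j(hD)$. Fix $\eta$ so small that $a\le\frac12$ on $\operatorname{supp}\theta_0$, that $a\ge2$ on $\operatorname{supp}\theta_2$, and that (25) gives, for small $h$,

$$-2\Theta_0^2\le\Theta_0P\Theta_0\le-\tfrac12\Theta_0^2,\qquad\Theta_2^2\le\Theta_2P\Theta_2\le C\langle hD\rangle^{2m}\Theta_2^2. \tag{26}$$

The semiclassical left symbol of $P\Theta_1$ is $(a-1)\theta_1+O(h)$ in $\mathcal S_0$. Therefore, in operator norm,

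$$\Theta_1P\Theta_1=\operatorname{Op}\big(\theta_1^2(a-1)\big)+O(h). \tag{27}$$

For every real $\mu$, the function $\theta_j(h\xi)$ differs by a constant from a symbol that is $O(h^\mu)$ in $S^\mu$. Indeed, subtract its value at $0$ if $\mu\ge0$, and its value at infinity if $\mu<0$. Taking $\mu=1-2m$ shows that $[\Theta_j,A_0]$ has a symbol that is $O(h^{1-2m})$ in $S^0$. Thus $\|[\Theta_j,P]\|=O(h)$, and

$$P-\sum_j\Theta_jP\Theta_j=\sum_j\Theta_j[\Theta_j,P]=O(h). \tag{28}$$

*Step 3: comparison symbols.* Let $\varphi$ be the Fourier transform of a real radial mollifier supported in $\{|x|\le\frac14\}$. Take the mollifier so concentrated that $\varphi\ge\frac12$ on $\operatorname{supp}\theta_0\cup\operatorname{supp}\theta_1$. Define

$$p_-=-2\theta_0^2+\theta_1^2(a-1)+\theta_2^2,\qquad p_+=\varphi^2\big(-\tfrac12\theta_0^2+\theta_1^2(a-1)\big)+C_3\theta_2^2.$$

These are $G$-invariant elements of $\mathcal S$, for a suitable $R$. The function $\varphi^2\langle\xi\rangle^{2m}$ is bounded. Hence (26)–(28) give, for sufficiently large constants $C_3$ and $C_4$,

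$$P\ge\operatorname{Op}(p_--C_4h)+h,\qquad\varphi(hD)P\varphi(hD)\le\operatorname{Op}(p_++C_4h). \tag{29}$$

We have $p_\pm\le-c$ where $a\le\frac12$, and $p_\pm\ge c$ where $a\ge2$. Where $\frac12<a<2$, we have $p_-=a-1$ and $p_+=\varphi^2(a-1)$ with $\varphi\ge\frac12$. By Euler's identity $\xi\cdot\nabla_\xi a=2ma$, the symbols $p_\pm\pm C_4h$ are therefore admissible, uniformly for small $h$. By homogeneity, for every bounded measurable $Z$,

$$I_Z\big(1_{\{p_\pm\pm C_4h<0\}}\big)=h^{-n}\big(\gamma(Z)+O(h|Z|)\big). \tag{30}$$

*Step 4: the upper bound.* The first inequality in (29) extends from $C_c^\infty(X)$ to the form domain of $A$. So $T_X(p_--C_4h)$ is negative definite on the span of the eigenfunctions counted by $N_\chi(\lambda)$. Proposition 9 and (30) give

$$N_\chi(\lambda)\le\frac{d_\chi^2}{|G|}\gamma(X)h^{-n}+Ch^{-n}\big(\omega_X(h)+h|X|\big). \tag{31}$$

*Step 5: the lower bound.* Let $X'=\{x\in X:\operatorname{dist}(x,\partial X)>h/3\}$. The operator $\varphi(hD)$ commutes with $G$ and maps $L^2(X')$ into $C_c^\infty(X)$.

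By the second inequality in (29), it maps each subspace on which $T_{X'}(p_++C_4h)$ is negative definite injectively onto a subspace on which $P$ is negative definite. The min-max principle, Proposition 9 and (30) give

$$N_\chi(\lambda)\ge\frac{d_\chi^2}{|G|}\gamma(X')h^{-n}-Ch^{-n}\big(\omega_{X'}(h)+h|X|\big). \tag{32}$$

*Step 6: the geometric terms.* For $|y|\le h/3$, both $X\setminus(X+y)$ and $X'\setminus(X'+y)$ consist of points of $X$ within distance $2h/3$ of $\partial X$. By (7),

$$\omega_X(h)\le3V_X(h),\qquad\omega_{X'}(h)\le3V_X(h).$$

Also $0\le\gamma(X)-\gamma(X')\le CV_X(h)$.

Finally, let $l$ be the least integer with $lh>\operatorname{diam}Y$. Then $|X|=\omega_X(lh)\le l\,\omega_X(h)$, so $h|X|\le CV_X(h)$. Inserting these bounds into (31) and (32) proves (3). ∎

*Proof of Corollary 2.* Test the coercivity assumption on $e^{isx\cdot\xi}u(x)$ with $u\in C_c^\infty(X)$, and let $s\to\infty$. This gives $a\ge c|\xi|^{2m}$ over $X$, and by continuity over $\overline X$. So Theorem 1 applies with $Y=\overline X$. Condition (1) implies $V_X(t)=O(t)$. ∎

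*Proof of Corollary 3.* The operator $(-\Delta)^m$ is a classical pseudodifferential operator, since its low-frequency part has a smooth kernel. All terms of (3) are unchanged when $(X,\lambda)$ is replaced by $(sX,s^{-2m}\lambda)$. For small $s$ we have $sX\subset\overline{B_1}$ and $s^{-2m}\lambda\ge\lambda_0$. Apply Theorem 1 with $Y=\overline{B_1}$. ∎
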